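# Almost sure uniqueness in Calderón's problem below Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Calderón's inverse conductivity problem in dimension $d\ge3$ for log-Gaussian conductivities of regularity $s>\frac12$, including those built from Matérn fields. We prove that the Dirichlet-to-Neumann map determines the conductivity within a set of full probability, which can be taken invariant under smooth perturbations. This is half a derivative below the known uniqueness theorems for general conductivities. We construct complex geometrical optics solutions by the operator norm approach from the random data theory of dispersive equations, as used by Seong (2021). We then show that the scattering transform converges after deterministic constants are subtracted, and that its limit determines the conductivity. An appendix explains why the Hilbert–Schmidt norm would not suffice.

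## 1. Introduction

### 1.1. Calderón's problem for rough conductivities

The purpose of this paper is to recover a rough random conductivity from boundary measurements. Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, and let $\gamma$ be bounded above and below by positive constants. Consider
$$\nabla\cdot(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f. \tag{1.1}$$
The Dirichlet-to-Neumann map is defined by
$$\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega).$$
Calderón [Cal] asked whether $\Lambda_\gamma$ determines $\gamma$.

In the plane, Astala and Päivärinta [AP] proved that it always does. For $d\ge3$, Sylvester and Uhlmann [SU] treated smooth conductivities. The regularity was lowered to $\frac32+\varepsilon$ derivatives by Brown [Br], and to $\frac32$ derivatives by Päivärinta, Panchenko, and Uhlmann [PPU]. Haberman and Tataru [HT] brought Bourgain spaces into the problem and reached $C^1$. Haberman [Hab] then obtained uniqueness in $W^{1,d}$ for $d=3,4$, and Caro and Rogers [CR] obtained it for all Lipschitz conductivities. See [HKL, PV] for further results with unbounded gradient.

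All these theorems require at least one weak derivative. The results that we know below this level rely on special structure, such as piecewise analyticity [KV] or an inclusion in a regular background [Isa]. To our knowledge, uniqueness in dimension $d\ge3$ has remained open for conductivities that have less than one derivative everywhere.

The standard models of random media are of this kind. Log-Gaussian conductivities also serve as priors in impedance tomography [DS], while the statistical guarantees in [AN] concern regular conductivities. For rough Gaussian potentials, [LPS, CHL] recover the local strength of the covariance from scattering data at many frequencies. Here we recover the sample itself, from static measurements.

### 1.2. Almost sure uniqueness

Let $Z$ be a continuous, centered, real stationary Gaussian field on $\mathbb R^d$ with
$$\mathbb E[Z(x)Z(y)]=\int e^{i(x-y)\cdot\xi}S(\xi)\,d\xi,\qquad 0\le S(\xi)\le C\langle\xi\rangle^{-d-2s}. \tag{1.2}$$
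The Matérn field is the case $S=\langle\xi\rangle^{-d-2s}$. Fix a real function $\chi\in C_c^\infty(\mathbb R^d)$ and an open ball $B$ containing $\overline\Omega$ and $\operatorname{supp}\chi$. Let $\mathcal C$ be the Banach space of real continuous functions vanishing outside $B$. We consider
$$\gamma=e^{2Y},\qquad Y=\chi Z\in\mathcal C.$$

**Theorem 1.1 (Almost sure uniqueness).** *Let $d\ge3$ and $s>\frac12$. There is a Borel set $\Sigma\subset\mathcal C$ with the following properties.*

(i) *$\mathbb P(\chi Z\in\Sigma)=1$.*

(ii) *If $Y\in\Sigma$ and $m\in C_c^\infty(B)$ is real, then $Y+m\in\Sigma$.*

(iii) *If $Y_1,Y_2\in\Sigma$ coincide outside $\Omega$ and $\Lambda_{e^{2Y_1}}=\Lambda_{e^{2Y_2}}$, then $Y_1=Y_2$.*

In (iii), the pair $(Y_1,Y_2)$ is arbitrary. In particular, $Y_2$ may be chosen with full knowledge of $Y_1$.

**Corollary 1.2.** *Assume in addition that $\chi$ vanishes outside $\Omega$. There is a Borel map $\mathcal R$ such that, almost surely,*
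$$\mathcal R\big(\Lambda_{e^{2(\chi Z+m)}}\big)=\chi Z+m\qquad\text{for every real }m\in C_c^\infty(\Omega).$$

Here $\Lambda_\gamma$ is identified with the sequence of its matrix entries against a countable dense subset of $H^{1/2}(\partial\Omega)$. The corollary says that the conditional law of $\gamma$ given $\Lambda_\gamma$ is a Dirac mass.

**Remark 1.3.** One may choose $\chi$ with $\{\chi\neq0\}=\Omega$. For a Matérn field with $\frac12<s<1$, the conductivity then almost surely fails to belong to $W^{1,1}(U)$ for every ball $U\Subset\Omega$. Indeed, otherwise the zero-one law and Fernique's theorem would give $\mathbb E\|Z(\cdot+y)-Z\|_{L^1(U')}\lesssim|y|$ for a ball $U'\Subset U$. This contradicts $\mathbb E|Z(x+y)-Z(x)|\sim|y|^s$. Thus none of the theorems above applies to these conductivities.

**Remark 1.4.** Theorem 1.1 is an almost sure statement, and $\Sigma$ depends on the law of $\chi Z$. We do not prove uniqueness among all Hölder conductivities. We also do not treat $s\le\frac12$, or fields that are rough at $\partial\Omega$ and unknown outside $\Omega$.

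### 1.3. The renormalized scattering transform

For smooth $Y$, one uses solutions $u=e^{\zeta\cdot x-Y}(1+\psi)$ of (1.1) with $\zeta\cdot\zeta=0$ and $|\zeta|\sim\tau\to\infty$. The remainder solves
$$(-\Delta-2\zeta\cdot\nabla)\psi=-q(1+\psi),\qquad q=\Delta Y+|\nabla Y|^2 .$$
The scattering transform $\mathbf t=\int q(1+\psi)e^{-ik\cdot x}dx$ is determined by $\Lambda_\gamma$ and tends to $\widehat q(k)$; see [Nac, Nov].

When $s<1$, the potential $q$ is undefined. If $Y$ is replaced by its mollification $Y_\tau$ at scale $\tau^{-1}$, the deterministic bound on the operator generating the Born series is $\tau^{1-s}$, which is large. We overcome this in three steps.

*Operator norm.* We borrow the method used by Seong [Seo] for the Zakharov–Yukawa system, which builds on [Bou, DNY]. One expands around an explicit solution and regards multiplication by the rough field as a random operator between Fourier restriction spaces. One then decomposes in modulation and estimates the operator norm, avoiding the Hilbert–Schmidt norm. In our setting the low-modulation pieces are controlled by multiplication operators, so scalar Gaussian moments take the place of the random tensor estimate. We obtain the bound $\tau^{\frac12-s+\varepsilon}$. Related gains from randomization appear in [CMS, Zin].

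*Concentration.* The Born series now converges, but the bound on the $j$th term of $\mathbf t$ is only $\tau^{1-j(s-\frac12)+\varepsilon}$. We show that the terms which are not small are nearly deterministic. More precisely, there are constants $b_{k,\tau}$ such that, almost surely,
$$\mathbf t_{k,\tau}(Y)-\widehat{q_\tau}(k)-b_{k,\tau}\longrightarrow0,\qquad q_\tau:=\Delta Y_\tau+|\nabla Y_\tau|^2. \tag{1.3}$$
As in quantitative homogenization [GO], we bound a variance by the sensitivity to the coefficient. This requires $L^4$ bounds on all the Born terms. We derive them from $L^2$ bounds, using stationarity and hypercontractivity.

*Inversion.* By (1.3), the data determine the Wick-ordered potential $\Delta Y+{:}|\nabla Y|^2{:}$. We show that two fields with the same Wick-ordered potential differ by a function in $H^{3/2}$. An energy identity then shows that they are equal.

### 1.4. Organization of the paper

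Section 2 contains notations and preliminary lemmas. Section 3 constructs the complex geometrical optics solutions by deterministic arguments. Section 4 proves the main results, assuming the probabilistic Proposition 4.1, which is proved in Section 5. Appendix A discusses the Hilbert–Schmidt norm.

## 2. Notations and preliminary lemmas

### 2.1. Notations

Let $B_r$ be the ball of radius $r$ centered at the origin. After a translation and a dilation, $B=B_1$. Since (1.2) becomes weaker as $s$ decreases, we assume
$$\tfrac12<s<\tfrac34,\qquad\delta:=s-\tfrac12 .$$
The letters $\tau,\mu,L$ denote dyadic numbers $\ge1$. We write $\widehat f(\xi)=\int fe^{-i\xi\cdot x}dx$. Functions supported in $B_3$ are also regarded as $2\pi$-periodic, and $P_L$ is the smooth Littlewood–Paley projector, with symbol supported in $|\xi|\le2L$.

Fix a real $\rho\in C_c^\infty(B_1)$ with $\widehat\rho(\xi)=1+O(|\xi|^d)$, and put $f_\tau=\tau^d\rho(\tau\cdot)*f$. Then
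$$\|f-f_\tau\|_{L^r}\lesssim\tau^{-2}\|f\|_{W^{2,r}},\qquad1\le r\le\infty. \tag{2.1}$$

We write $A_\tau\lessapprox A'_\tau$ if $A_\tau\le C_\varepsilon\tau^\varepsilon A'_\tau$ for every $\varepsilon>0$. For random $A_\tau$ and deterministic $A_\tau'$, we write $A_\tau\prec A'_\tau$ if $(\mathbb E|A_\tau|^p)^{1/p}\lessapprox A'_\tau$ for every finite $p$. Such bounds can be multiplied, by Hölder's inequality. By the Borel–Cantelli lemma, $A_\tau\prec A'_\tau$ implies $|A_\tau|\lessapprox A'_\tau$ almost surely.

### 2.2. Fourier restriction norm method

Fix $k\in\mathbb Z^d$ and let $\tau\ge\max(4,|k|)$. Since $d\ge3$, there is an orthonormal basis $e_1,\dots,e_d$ with $e_1,e_2\perp k$. In this subsection, in Section 3, and in Subsections 5.1–5.3, we use the coordinates given by this basis and allow constants to depend on $k$. We denote by $\mathbb T$ the cube $(-\pi,\pi)^d$ in these coordinates. Set
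$$\zeta=\tau e_1+i\Big(\sqrt{\tau^2-|k|^2/4}\;e_2-\tfrac k2\Big),\qquad \mathsf p(\xi)=|\xi|^2-2i\zeta\cdot\xi .$$
Then $\zeta\cdot\zeta=0$ and $\mathsf p(0)=\mathsf p(k)=0$.

Following Hähner [Häh], let $\mathcal H$ be the space of $H^1_{\rm loc}$ functions that are $2\pi$-antiperiodic in $x_1$ and $2\pi$-periodic in the other variables. Their frequencies lie in $\mathbb Z^d+\frac12e_1$. We have $|\operatorname{Im}\mathsf p(\xi)|=2\tau|\xi_1|$ for all $\xi$, and $|\mathsf p(\xi)|\ge\frac12|\xi|^2$ for $|\xi|\ge4\tau$. Hence, on this shifted lattice,
$$|\mathsf p(\pm\xi)|\gtrsim\tau\,\min(\langle\xi_1\rangle,\tau)\,\langle\xi/\tau\rangle^2. \tag{2.2}$$
On $\mathcal H\times\mathcal H$, define the bilinear form
$$\mathcal E(\phi,\phi')=\int_{\mathbb T}(\nabla+\zeta)\phi\cdot(\nabla-\zeta)\phi'=\int_{\mathbb T}(\mathsf p(D)\phi)\,\phi'=\int_{\mathbb T}\phi\;\mathsf p(-D)\phi' .$$

The variable $\xi_1$ plays the role of the modulation. Let $1=\sum_{1\le\mu\le\tau}Q_\mu$ be a smooth Littlewood–Paley decomposition in $\xi_1$, in which the last piece $Q_\tau$ collects all the frequencies $|\xi_1|\gtrsim\tau$. These operators are uniformly bounded on $L^r$ for $1\le r\le\infty$. For periodic or antiperiodic functions, put
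$$\|f\|_{\sigma,r}=\sum_{\mu\le\tau}\mu^\sigma\|Q_\mu f\|_{L^r(\mathbb T)},\qquad \mathbf D\phi=(\phi,\tau^{-1}\nabla\phi),\qquad[\phi]_r=\|\mathbf D\phi\|_{\frac12,r}.$$
For fixed $\tau$, the norm $[\,\cdot\,]_2$ is equivalent to the $H^1$ norm on $\mathcal H$. Operator norms on $\mathcal H$ refer to $[\,\cdot\,]_2$. Directly from the definition,
$$\|f\|_{-\frac12,\infty}\lesssim\|f\|_{L^\infty},\qquad\|f\|_{L^r}\le\|f\|_{\frac12,r}\lesssim\|f\|_{L^r}+\|\partial_1f\|_{L^r}. \tag{2.3}$$

**Lemma 2.1 (Product estimates).** *If $\frac1r=\frac1{r_1}+\frac1{r_2}$, then*
$$\|fg\|_{\frac12,r}\lesssim\|f\|_{\frac12,r_1}\|g\|_{\frac12,r_2}.$$
*For periodic $f$ and $g$, we also have $\big|\int_{\mathbb T}fg\big|\lesssim\|f\|_{-\frac12,\infty}\|g\|_{\frac12,1}$.*

*Proof.* The function $Q_\mu(Q_{\mu_1}f\,Q_{\mu_2}g)$ vanishes unless $\mu\lesssim\max(\mu_1,\mu_2)$. The sum of $\mu^{1/2}$ over such $\mu$ is $O((\mu_1\mu_2)^{1/2})$, so the first bound follows from Hölder's inequality. For the second, $\int Q_{\mu_1}f\,Q_{\mu_2}g=0$ unless $\mu_1\sim\mu_2$. ∎

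**Lemma 2.2.** *Let $\ell$ be a linear functional on $\mathcal H$ with $|\ell(\phi)|\le A[\phi]_2$. There is a unique $\psi\in\mathcal H$ with $\mathcal E(\psi,\cdot)=\ell$, and*
$$[\psi]_2\lesssim\tau^{-1}(\log\tau)A .$$
*The same holds for the equation $\mathcal E(\cdot,\psi)=\ell$.*

*Proof.* As in [HT], set $\|\phi\|_{X^\pm}^2=\sum_\xi|\mathsf p(\pm\xi)||\widehat\phi(\xi)|^2$. By (2.2) and the Cauchy–Schwarz inequality in $\mu$,
$$[\phi]_2\lesssim(\tau^{-1}\log\tau)^{1/2}\|\phi\|_{X^\pm}. \tag{2.4}$$
The form $\mathcal E$ identifies $X^+$ with the dual of $X^-$. Apply (2.4) once to the test function and once to $\psi$. ∎

### 2.3. Tools from stochastic analysis

Let $Y=\chi Z$. For a trigonometric polynomial $g$, (1.2) gives
$$\mathbb E\Big|\int Yg\Big|^2\lesssim\|\chi g\|^2_{H^{-s-d/2}(\mathbb R^d)}\lesssim\|g\|^2_{H^{-s-d/2}(\mathbb T)} .$$
Equivalently, for any orientation of the cube,
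$$\mathbb E\Big|\sum_\xi c(\xi)\widehat Y(\xi)\Big|^2\lesssim\sum_\xi|c(\xi)|^2\langle\xi\rangle^{-2s-d}. \tag{2.5}$$
This remains true if $\chi$ is replaced by any of its derivatives.

Let $H_Y\subset\mathcal C$ be the Cameron–Martin space of $Y$. By (2.5) and duality, $H_Y$ embeds in $H^{s+d/2}$. Since $s+\frac d2>2$,
$$\|h\|_{H^2}\lesssim\|h\|_{H_Y}. \tag{2.6}$$

We use two standard facts; see [Bog, Chapter 5].

**Lemma 2.3.** *Let $F$ be a continuous complex polynomial of degree at most $n$ on $\mathcal C$, and let $\partial_h$ denote differentiation in the direction $h$.*

(i) *(Wiener chaos estimate.) For $2\le p<\infty$, we have $(\mathbb E|F(Y)|^p)^{1/p}\le C_{n,p}(\mathbb E|F(Y)|^2)^{1/2}$.*

(ii) *(Poincaré inequality.) We have $\operatorname{Var}F(Y)\le2\,\mathbb E\sup_{\|h\|_{H_Y}\le1}|\partial_hF(Y)|^2$.*

## 3. Complex geometrical optics solutions

In this section, $Y\in\mathcal C$ is deterministic and $\gamma=e^{2Y}$.

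### 3.1. A frequency-dependent gauge transform

We apply the Liouville transform only to the mollified field, in the spirit of [PPU]. Put $a(z)=e^{2z}-1$. Expanding and integrating by parts gives, for $\phi,\phi'\in\mathcal H$,
$$\int_{\mathbb T}\gamma\,(\nabla+\zeta)(e^{-Y_\tau}\phi)\cdot(\nabla-\zeta)(e^{-Y_\tau}\phi')=\mathcal E(\phi,\phi')+V(\phi,\phi'), \tag{3.1}$$
where
$$V(\phi,\phi')=\int_{\mathbb T}q_\tau\phi\phi'+\int_{\mathbb T}a(Y-Y_\tau)\,(\nabla+\zeta-\nabla Y_\tau)\phi\cdot(\nabla-\zeta-\nabla Y_\tau)\phi'. \tag{3.2}$$

For a bounded periodic matrix function $M$, define a form $V_M$ and operators $T_M,T'_M$ on $\mathcal H$ by
$$V_M(\phi,\phi')=\tau^2\int_{\mathbb T}\mathbf D\phi\cdot M\,\mathbf D\phi',\qquad\mathcal E(T_M\phi,\phi')=\mathcal E(\phi,T'_M\phi')=-V_M(\phi,\phi').$$
Introduce the linear functions of $Y$
$$\eta=(\eta_0,\eta_1,\eta_2)=\big(\tau^{-2}\Delta Y_\tau,\ \tau^{-1}\nabla Y_\tau,\ Y-Y_\tau\big).$$
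Then $V=V_{\Phi(\eta)}$, where the matrix $\Phi(\eta)$ is given by
$$\mathbf D\phi\cdot\Phi(\eta)\mathbf D\phi'=(\eta_0+|\eta_1|^2)\phi\phi'+a(\eta_2)\Big(\tfrac{\nabla+\zeta}\tau-\eta_1\Big)\phi\cdot\Big(\tfrac{\nabla-\zeta}\tau-\eta_1\Big)\phi' .$$
The function $\Phi$ vanishes at $0$, and its linear part involves only $\eta_0$ and $\eta_2$. It depends on $\tau$ only through the bounded vector $\zeta/\tau$. We write $T,T'$ for the operators associated with $V$.

Fix an integer $J>1/\delta$; in particular $J\ge5$. A superscript $\sharp$ means that $a$ has been replaced by its Taylor polynomial of degree $J$. Thus $\Phi^\sharp$, $V^\sharp$, $T^\sharp$, and $T'^\sharp$ are polynomials in $Y$.

### 3.2. Operator estimates

We measure $Y$ by the seminorm
$$\mathcal N=\mathcal N_{k,\tau}(Y)=\tau^s\|\eta\|_{L^\infty}+\tau^{1+\delta}\|(\eta_0,\eta_2)\|_{-\frac12,\infty}+\tau\|\eta_1\|_{-\frac12,\infty}.$$
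Exponents denoted by $C$ may depend on $J$.

**Lemma 3.1.** *We have*
$$|V_M(\phi,\phi')|\lesssim\tau^2\|M\|_{-\frac12,\infty}[\phi]_2[\phi']_2,\qquad\|T_M\|+\|T'_M\|\lesssim\tau\log\tau\,\|M\|_{-\frac12,\infty}. \tag{3.3}$$
*Moreover,*
$$\|\Phi^\sharp(\eta)\|_{-\frac12,\infty}\lesssim\tau^{-1-\delta}(1+\mathcal N)^C. \tag{3.4}$$
*If $\mathcal N\le\tau^s$, then (3.4) also holds for $\Phi$.*

*Proof.* The bounds (3.3) follow from Lemmas 2.1 and 2.2. The linear part of $\Phi^\sharp(\eta)$ satisfies (3.4) by the definition of $\mathcal N$. The remaining part is at least quadratic, so its $L^\infty$ norm is $O(\tau^{-2s}(1+\mathcal N)^C)$. Now use (2.3) and $2s=1+2\delta$. If $\mathcal N\le\tau^s$, then $|\eta|\le1$ and the same argument applies to $\Phi$. ∎

Fix $\chi_0\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. Let $\phi_0,\phi_0'\in\mathcal H$ be the antiperiodic extensions of $\chi_0$ and $\chi_0e^{-ik\cdot x}$. Then $[\phi_0]_r+[\phi_0']_r\lesssim1$ for every $r$. The coefficients of $V$ are supported in $B_{3/2}$.

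**Lemma 3.2.** *Let $h\in\mathcal C$ and $(r,\tilde r)\in\{(2,4),(\infty,2)\}$. Then*
$$|\partial_hV^\sharp(\phi,\phi')|\lesssim(1+\mathcal N)^C\|h\|_{W^{2,r}}[\phi]_{\tilde r}[\phi']_{\tilde r}, \tag{3.5}$$
$$\big|\partial_h\big(V^\sharp(\phi_0,\phi_0')-\widehat{q_\tau}(k)\big)\big|\lesssim\tau^{-2\delta}(1+\mathcal N)^C\|h\|_{H^2}. \tag{3.6}$$
*If $\mathcal N\le\tau^s$, the same bounds hold for $V$.*

*Proof.* We have $\partial_hV^\sharp=V_M$ with $M=\sum_{i=0}^2\partial_{\eta_i}\Phi^\sharp(\eta)\,\eta_i(h)$.

For $i=0,2$, the first factor is bounded by a constant times $(1+\mathcal N)^C$. Also $\|\eta_i(h)\|_{L^r}\lesssim\tau^{-2}\|h\|_{W^{2,r}}$, by (2.1). Hölder's inequality bounds these two contributions.

For $i=1$, the function $\partial_{\eta_1}\Phi^\sharp$ vanishes at $0$. Separating its linear part as before, and using (2.3), we get
$$\|\partial_{\eta_1}\Phi^\sharp(\eta)\|_{-\frac12,\infty}\lesssim\tau^{-1}(1+\mathcal N)^C,\qquad\|\eta_1(h)\|_{\frac12,r}\lesssim\tau^{-1}\|h\|_{W^{2,r}}.$$
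Lemma 2.1 now gives (3.5).

Next, (3.2) and the definition of $\zeta$ give
$$V^\sharp(\phi_0,\phi_0')-\widehat{q_\tau}(k)=\int a^\sharp(Y-Y_\tau)\Big(|\nabla Y_\tau|^2+ik\cdot\nabla Y_\tau-\tfrac12|k|^2\Big)e^{-ik\cdot x}dx .$$
Up to a factor $(1+\mathcal N)^C$, differentiating $a^\sharp$ contributes $\tau^{2-2s}\|h-h_\tau\|_{L^2}$, and differentiating the bracket contributes $\tau^{1-2s}\|\nabla h\|_{L^2}$. This proves (3.6). The proof for $V$ is the same. ∎

### 3.3. The scattering transform

Suppose that $\|T\|,\|T'\|<1$. We set
$$\phi=\sum_{j\ge0}T^j\phi_0,\qquad\phi'=\sum_{j\ge0}T'^j\phi_0',\qquad\mathbf t_{k,\tau}(Y)=V(\phi,\phi_0').$$

**Lemma 3.3.** *Let $Y_1,Y_2\in\mathcal C$ coincide outside $\Omega$, and suppose that $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, where $\gamma_i=e^{2Y_i}$. Then $\mathbf t_{k,\tau}(Y_1)=\mathbf t_{k,\tau}(Y_2)$ whenever both are defined.*

*Proof.* Let $f=\mathsf p(D)\phi_0$ and $f'=\mathsf p(-D)\phi_0'$. Both vanish on $B_{3/2}$, because $\mathsf p(0)=\mathsf p(k)=0$.

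Since $1-T$ is invertible, $\phi$ is the unique element of $\mathcal H$ with $(\mathcal E+V)(\phi,w)=\int_{\mathbb T}fw$ for all $w\in\mathcal H$. Multiplication by $e^{-Y_\tau}$ is an isomorphism of $\mathcal H$, and $Y_\tau=0$ in $\mathbb T\setminus B_{3/2}$. By (3.1), $U=e^{-Y_\tau}\phi$ is therefore the unique solution in $\mathcal H$ of
$$\int_{\mathbb T}\gamma\,\nabla(e^{\zeta\cdot x}U)\cdot\nabla(e^{-\zeta\cdot x}w)=\int_{\mathbb T}fw\qquad\text{for all }w\in\mathcal H. \tag{3.7}$$
Moreover,
$$\mathbf t_{k,\tau}(Y)=-\mathcal E(\phi-\phi_0,\phi_0')=-\int_{\mathbb T}(U-\phi_0)f'. \tag{3.8}$$

Let $U_1,U_2$ be the solutions for $\gamma_1,\gamma_2$. The function $e^{\zeta\cdot x}U_1$ is $\gamma_1$-harmonic in $\Omega$. Replace it in $\Omega$ by the $\gamma_2$-harmonic function with the same trace. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, and $\gamma_1=\gamma_2$ outside $\Omega$, this produces a solution of (3.7) for $\gamma_2$. By uniqueness, $U_1=U_2$ in $\mathbb T\setminus\Omega$. The claim follows from (3.8). ∎

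We next compare $\mathbf t$ with the polynomial
$$F_{k,\tau}(Y)=\sum_{j=0}^{J-1}V^\sharp\big((T^\sharp)^j\phi_0,\phi_0'\big)-\widehat{q_\tau}(k). \tag{3.9}$$

**Lemma 3.4.** *Suppose that $\mathcal N_{k,\tau}(Y)\lessapprox1$. Then $R_\tau(Y):=\mathbf t_{k,\tau}(Y)-\widehat{q_\tau}(k)$ is defined for large $\tau$, and*
$$R_\tau(Y)-F_{k,\tau}(Y)\to0 .$$
*For real $m\in C_c^\infty(B_1)$, we also have $\mathcal N_{k,\tau}(Y+m)\lessapprox1$ and $R_\tau(Y+m)-R_\tau(Y)\to0$.*

*Proof.* By Lemma 3.1, the operators $T,T',T^\sharp,T'^\sharp$ have norm $\lessapprox\tau^{-\delta}$ for large $\tau$. Hence
$$[\phi-\phi_0]_2+[\phi'-\phi_0']_2\lessapprox\tau^{-\delta}, \tag{3.10}$$
and the same holds for the $\sharp$ versions.

Let $\widetilde V$ be another form with convergent Born series, and let $\widetilde\phi$ and $\widetilde{\mathbf t}$ be the associated objects. Evaluating $\mathcal E(\widetilde\phi-\phi_0,\phi'-\phi_0')$ by each of the two equations gives
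$$\widetilde V(\widetilde\phi,\phi'-\phi_0')=V(\widetilde\phi-\phi_0,\phi').$$
Taking $\widetilde V=V$ shows that $\mathbf t=V(\phi_0,\phi')$. In general, we then obtain
$$\widetilde{\mathbf t}-\mathbf t=(\widetilde V-V)(\widetilde\phi,\phi'). \tag{3.11}$$

Apply this with $\widetilde V=V^\sharp$. Since $\|\Phi(\eta)-\Phi^\sharp(\eta)\|_{L^\infty}\lessapprox\tau^{-(J+1)s}$, we get
$$|\mathbf t^\sharp-\mathbf t|\lessapprox\tau^{2-(J+1)s}\to0 .$$
By Lemma 3.1, the terms of $\mathbf t^\sharp$ with $j\ge J$ sum to $\lessapprox\tau^{1-\delta-J\delta}\to0$. This proves the first claim.

By (2.1) and (2.3), $\mathcal N_{k,\tau}(m)\lesssim1$. Hence $\mathcal N_{k,\tau}(Y+\theta m)\lessapprox1$ uniformly for $\theta\in[0,1]$. By (3.11), with $\widetilde\phi$ associated with $Y+m$,
$$\mathbf t_{k,\tau}(Y+m)-\mathbf t_{k,\tau}(Y)=\int_0^1\partial_mV\big|_{Y+\theta m}(\widetilde\phi,\phi')\,d\theta .$$
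By (3.10) and (3.5) with $r=\infty$, replacing $(\widetilde\phi,\phi')$ by $(\phi_0,\phi_0')$ produces an error $\lessapprox\tau^{-\delta}$. The last claim now follows from (3.6). ∎

## 4. Almost sure uniqueness

In this section, Fourier series refer to the original coordinates.

### 4.1. The set of full probability

For $k\in\mathbb Z^d$, put
$$b_{k,\tau}=\mathbb E\,F_{k,\tau}(\chi Z),\qquad W_{k,\tau}(Y)=\big(|\nabla Y_{2\tau}|^2-|\nabla Y_\tau|^2\big)^{\wedge}(k).$$
We can write
$$W_{k,\tau}(Y)=\sum_{\xi+\xi'=k}w_\tau(\xi,\xi')\widehat Y(\xi)\widehat Y(\xi'),\qquad|w_\tau(\xi,\xi')|\lesssim|\xi||\xi'|\min\Big(1,\frac{|\xi|+|\xi'|}\tau\Big)^d, \tag{4.1}$$
with $w_\tau$ symmetric. The bound follows from the choice of $\rho$.

Let $\Sigma$ be the set of $Y\in\mathcal C$ satisfying the following conditions, where the constants may depend on $Y$.

(a) $Y\in C^\sigma$ for every $\sigma<s$, and $|\widehat Y(k)|\lesssim\langle k\rangle^{-(d+1)/2}$ on $\mathbb Z^d$.

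(b) $\mathcal N_{k,\tau}(Y)\lessapprox1$ for each $k\in\mathbb Z^d$.

(c) The convergence (1.3) holds for each $k\in\mathbb Z^d$.

(d) $\max_{|k|\le\tau}|W_{k,\tau}(Y)-\mathbb E\,W_{k,\tau}(\chi Z)|\lessapprox\tau^{2-2s-d/2}$.

These are countably many Borel conditions, so $\Sigma$ is Borel. Part (i) of Theorem 1.1 is the following statement, which we prove in Section 5.

**Proposition 4.1.** *Almost surely, $\chi Z\in\Sigma$.*

*Proof of Theorem 1.1 (ii).* Adding $m$ preserves (a), and it preserves (b) and (c) by Lemma 3.4. For (d), note that (4.1) implies
$$|w_\tau(\xi,\xi')|\lesssim\tau^{-(d-1)/2}\big(\langle\xi\rangle\langle\xi'\rangle\big)^{(d+1)/2}.$$
By (a) and the rapid decay of $\widehat m$,
$$|W_{k,\tau}(Y+m)-W_{k,\tau}(Y)|\lesssim\tau^{-(d-1)/2}\le\tau^{2-2s-d/2},$$
uniformly in $k$. The last inequality uses $s<\frac34$. ∎

### 4.2. The proof of Theorem 1.1 (iii)

Let $Y_1,Y_2$ be as in the statement. Set
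$$h=Y_1-Y_2,\qquad g=Y_1+Y_2,\qquad r_\tau=\nabla h_\tau\cdot\nabla g_\tau=|\nabla Y_{1,\tau}|^2-|\nabla Y_{2,\tau}|^2 .$$

**Step 1: an approximate equation.** By Lemma 3.3 and (c),
$$(\Delta h_\tau+r_\tau)^\wedge(k)\to0\qquad\text{for every }k\in\mathbb Z^d. \tag{4.2}$$
Thus $\widehat{r_\tau}(k)\to|k|^2\widehat h(k)$. Also,
$$\widehat{r_{2\tau}}(k)-\widehat{r_\tau}(k)=W_{k,\tau}(Y_1)-W_{k,\tau}(Y_2).$$
Fix $\sigma=\frac12+\theta$ with $0<\theta<\delta$. Summing (d) over the dyadic scales above $\tau$ gives
$$\max_{|k|\le\tau}\big||k|^2\widehat h(k)-\widehat{r_\tau}(k)\big|\lesssim\tau^{2-2\sigma-d/2}.$$
For $L\ge2$ and $\tau\ge2L$, Plancherel's theorem and $d\ge3$ yield
$$L^2\|P_Lh\|_{L^2}\lesssim\|P_Lr_\tau\|_{L^2}+L^{3/2}\tau^{-\frac12-2\theta}. \tag{4.3}$$

**Step 2: the difference is regular.** Suppose that $h\in H^\alpha$ with $\alpha\in\{\frac12,1,\frac54\}$. Split $\nabla g_\tau$ into the frequencies $\lesssim L$ and the dyadic blocks $L'\gg L$. In $P_Lr_\tau$, each of the latter interacts only with the frequencies $\sim L'$ of $\nabla h_\tau$. Since $g\in C^\sigma$ and $0<2-\alpha-\sigma<1$,
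$$\begin{aligned}\|P_Lr_\tau\|_{L^2}&\lesssim\|\nabla h_\tau\|_{L^2}L^{1-\sigma}+\sum_{L'\gg L}(L')^{2-\alpha-\sigma}\langle L'/\tau\rangle^{-2}\\&\lesssim\tau^{\max(1-\alpha,0)}L^{\frac12-\theta}+\tau^{\frac32-\alpha-\theta}.\end{aligned}\tag{4.4}$$

By (a), we start with $h\in H^{1/2}$. We apply (4.3) and (4.4) three times.

- With $\alpha=\frac12$ and $\tau\sim L$, the right side of (4.3) is $O(L^{1-\theta})$. Hence $h\in H^1$.
- With $\alpha=1$ and $\tau\sim L^{3/2}$, it is $O(L^{\frac34-\theta})$. Hence $h\in H^{5/4}$.
- With $\alpha=\frac54$ and $\tau\sim L^2$, it is $O(L^{\frac12-\theta})$. Hence $h\in H^{3/2}$.

**Step 3: the energy identity.** Since $\sigma>\frac12$, multiplication is continuous from $H^{1/2}\times B^{\sigma-1}_{\infty,\infty}$ to $H^{-1/2}$. This follows from the paraproduct and remainder estimates [BCD, Theorems 2.82 and 2.85].

We have $h_\tau\to h$ in $H^{3/2}$ and $g_\tau\to g$ in $C^\sigma$. Therefore $\Delta h_\tau+r_\tau$ converges in $H^{-1/2}$, and its limit is zero by (4.2). On the other hand,
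$$\int e^{g_\tau}|\nabla h_\tau|^2=-\int(\Delta h_\tau+r_\tau)\,e^{g_\tau}h_\tau .$$
The functions $e^{g_\tau}h_\tau$ are bounded in $C^\sigma\subset H^{1/2}$, so the right side tends to zero. The weights $e^{g_\tau}$ are uniformly bounded below. Thus $\nabla h=0$. Since $h$ vanishes outside $B_1$, we conclude that $h=0$. ∎

*Proof of Corollary 1.2.* The map $Y\mapsto\Lambda_{e^{2Y}}$ is continuous. By Theorem 1.1, it is injective on the Borel set $\{Y\in\Sigma:Y=0\text{ outside }\Omega\}$. Almost surely, this set contains $\chi Z+m$ for every $m$ in the statement. By the Lusin–Souslin theorem [Kec, Corollary 15.2], the image is Borel and the inverse is a Borel map. Extend this inverse by zero. ∎

## 5. Random operator estimates

Throughout this section, $Y=\chi Z$.

### 5.1. The operator norm

**Lemma 5.1.** *We have $\mathcal N_{k,\tau}(Y)\prec1$. The same holds with $\chi$ replaced by any of its derivatives.*

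*Proof.* Each $\eta_i$ is a Fourier multiplier applied to $Y$. On the support of $P_L$, its symbol is $O(m_{i,L})$, where
$$m_{0,L}=m_{2,L}=\min(1,L/\tau)^2,\qquad m_{1,L}=\min(1,L/\tau).$$
By (2.5), the Gaussian variable $P_L\eta_i(x)$ has variance $O(m_{i,L}^2L^{-2s})$.

If $\mu<\tau$, there are $O(\mu L^{d-1})$ lattice points with $|\xi|\lesssim L$ and $|\xi_1|\lesssim\mu$. Applying $Q_\mu$ therefore multiplies the bound on the variance by $\mu/L$. If $\mu=\tau$, we keep the original bound.

We now use Gaussian moment bounds and Bernstein's inequality $\|P_Lf\|_{L^\infty}\lesssim L^{d/p}\|P_Lf\|_{L^p}$ with $p$ large. For all finite $p$ and all $\varepsilon>0$, this gives
$$\big(\mathbb E\|P_L\eta_i\|_{L^\infty}^p\big)^{1/p}\lesssim m_{i,L}L^{-s+\varepsilon}, \tag{5.1}$$
$$\mu^{-1/2}\big(\mathbb E\|Q_\mu P_L\eta_i\|_{L^\infty}^p\big)^{1/p}\lesssim m_{i,L}L^{-s+\varepsilon}\min(L,\tau)^{-1/2}. \tag{5.2}$$

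The sum of (5.1) over $L$ is $O(\tau^{-s+\varepsilon})$. The sum of (5.2) over $L$ is $O(\tau^{-1-\delta+\varepsilon})$ for $i=0,2$. For $i=1$ it is $O(\tau^{-1+\varepsilon})$, because $s>\frac12$. Finally, there are only $O(\log\tau)$ values of $\mu$. ∎

Together with Lemma 3.1, this gives
$$\|T^\sharp\|+\|T'^\sharp\|\prec\tau^{-\delta}. \tag{5.3}$$

### 5.2. Integrability of the Born terms

Put $\psi_j=(T^\sharp)^j\phi_0$ and $\psi'_j=(T'^\sharp)^j\phi_0'$. By (5.3), $[\psi_j]_2\prec\tau^{-j\delta}$. Passing to $L^4$ by Sobolev embedding would lose a power of $\tau$. The next lemma shows that no such loss occurs.

**Lemma 5.2.** *For $0\le j<J$, we have $[\psi_j]_4+[\psi_j']_4\prec\tau^{-j\delta}$.*

*Proof.* We treat $\psi_j$, since the proof for $\psi'_j$ is identical. The idea is to translate the cutoffs while keeping $Z$ fixed.

For $y\in B_1$, let $T^y$ be the operator $T^\sharp$ built from $Y^y=\chi(\cdot-y)Z$. Set
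$$\psi^y=(T^y)^j\,\phi_0(\cdot-y),\qquad\psi^{(\beta)}=\partial_y^\beta\psi^y\big|_{y=0}.$$
The map $y\mapsto\psi^y$ is smooth with values in $\mathcal H$.

Consider any derivative in $y$ of $\Phi^\sharp(\eta(Y^y))$ at $y=0$. It consists of the linear part of $\Phi^\sharp$, evaluated at $\pm\eta((\partial^{\beta}\chi)Z)$, and of products of at least two components of vectors $\eta((\partial^{\beta'}\chi)Z)$. By Lemma 5.1 and the proof of (3.4), its $\|\cdot\|_{-\frac12,\infty}$ norm is $\prec\tau^{-1-\delta}$. By (3.3), each derivative of $T^y$ at $y=0$ therefore has norm $\prec\tau^{-\delta}$. The Leibniz rule gives
$$[\psi^{(\beta)}]_2\prec\tau^{-j\delta},\qquad|\beta|\le d. \tag{5.4}$$

Let $\Pi$ be a smooth projection onto a finite ball of frequencies. Put
$$G^y=\Pi Q_\mu\mathbf D\psi^y,\qquad G^{(\beta)}=\Pi Q_\mu\mathbf D\psi^{(\beta)} .$$
All the operations involved commute with translations. Displaying the dependence on $Z$, we have
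$$G^{y+y'}[Z](x)=G^{y'}[Z(\cdot+y)](x-y).$$
Since $Z$ is stationary, $\partial_y^\beta G^y(x)$ has the same law as $G^{(\beta)}(x-y)$. The Sobolev embedding $H^d(B_1)\subset C(\overline{B_1})$ in the variable $y$ now gives, for every $x$,
$$\mathbb E|G^0(x)|^2\lesssim\sum_{|\beta|\le d}\int_{B_1}\mathbb E|G^{(\beta)}(x-y)|^2dy\lesssim\sum_{|\beta|\le d}\mathbb E\|Q_\mu\mathbf D\psi^{(\beta)}\|_{L^2(\mathbb T)}^2 .$$
By (5.4), the right side is $\lessapprox\mu^{-1}\tau^{-2j\delta}$, uniformly in $x$, $\mu$, and $\Pi$.

The components of $G^0(x)$ are continuous polynomials in $Y$ of degree at most $j(J+2)$. Apply Lemma 2.3 (i) and integrate in $x$. For every $p\ge4$,
$$\big(\mathbb E\|G^0\|_{L^4(\mathbb T)}^p\big)^{1/p}\lessapprox\mu^{-1/2}\tau^{-j\delta}.$$
Let $\Pi$ tend to the identity and use Fatou's lemma. Multiplying by $\mu^{1/2}$ and summing over $\mu\le\tau$ completes the proof. ∎

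### 5.3. Concentration of the scattering transform

**Lemma 5.3.** *For each $k\in\mathbb Z^d$, we have $\operatorname{Var}F_{k,\tau}(Y)\lessapprox\tau^{-2\delta}$.*

*Proof.* The definitions of $T^\sharp$ and $T'^\sharp$ imply
$$V^\sharp(T^\sharp w,w')=V^\sharp(w,T'^\sharp w'),\qquad V^\sharp\big((\partial_hT^\sharp)w,w'\big)=(\partial_hV^\sharp)(w,T'^\sharp w').$$
Differentiating (3.9), we therefore obtain
$$\partial_hF_{k,\tau}=\partial_h\big(V^\sharp(\phi_0,\phi_0')-\widehat{q_\tau}(k)\big)+\sum_{1\le i+j<J}(\partial_hV^\sharp)(\psi_i,\psi'_j).$$
Use (2.6), (3.6), and (3.5) with $r=2$. Then Lemmas 5.1 and 5.2 give
$$\sup_{\|h\|_{H_Y}\le1}|\partial_hF_{k,\tau}|\lesssim(1+\mathcal N)^C\Big(\tau^{-2\delta}+\sum_{1\le i+j<J}[\psi_i]_4[\psi_j']_4\Big)\prec\tau^{-\delta}.$$
The claim follows from Lemma 2.3 (ii). ∎

### 5.4. The proof of Proposition 4.1

We verify conditions (a)–(d).

The argument for (5.1) gives $(\mathbb E\|P_LY\|_{L^\infty}^p)^{1/p}\lesssim L^{-s+\varepsilon}$. Also, $\widehat Y(k)$ is Gaussian with variance $O(\langle k\rangle^{-2s-d})$. Since $s>\frac12$, the Borel–Cantelli lemma gives (a).

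Condition (b) follows from Lemma 5.1.

By Lemma 5.3, $\sum_\tau\mathbb E|F_{k,\tau}(Y)-b_{k,\tau}|^2<\infty$, where the sum is over dyadic $\tau$. Thus $F_{k,\tau}(Y)-b_{k,\tau}\to0$ almost surely. Together with (b) and Lemma 3.4, this gives (c).

It remains to prove (d). By (2.5), the Gaussian family $\langle\xi\rangle^{s+d/2}\widehat Y(\xi)$ has a bounded covariance operator on $\ell^2$. The variance of a quadratic form in this family is therefore bounded by a constant times the sum of the squared moduli of its coefficients. Hence
$$\operatorname{Var}W_{k,\tau}(Y)\lesssim\sum_{\xi+\xi'=k}|w_\tau(\xi,\xi')|^2\langle\xi\rangle^{-2s-d}\langle\xi'\rangle^{-2s-d}.$$
Group the terms according to $\max(\langle\xi\rangle,\langle\xi'\rangle)\sim L$ and use (4.1). Uniformly in $k$, we get
$$\operatorname{Var}W_{k,\tau}(Y)\lesssim\sum_L\min(1,L/\tau)^{2d}\,L^{4-4s-d}\lesssim\tau^{4-4s-d}.$$
There are $O(\tau^d)$ values of $k$ with $|k|\le\tau$. Lemma 2.3 (i) with large $p$ then gives
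$$\max_{|k|\le\tau}|W_{k,\tau}(Y)-\mathbb E\,W_{k,\tau}(Y)|\prec\tau^{2-2s-d/2},$$
which implies (d) almost surely. This proves Proposition 4.1 and completes the proof of Theorem 1.1. ∎

## Appendix A. Comparison with the Hilbert–Schmidt norm

The following computation is not used in the proofs. Let $Y$ be a periodic Gaussian field with $\mathbb E|\widehat Y(\xi)|^2\sim\langle\xi\rangle^{-d-2s}$, whose Fourier coefficients are independent up to conjugation. In the norms $X^\pm$, multiplication by $\Delta Y_\tau$ is represented, up to a constant factor, by the random matrix
$$A(\xi,\xi')=|\mathsf p(\xi)|^{-1/2}\,\widehat{\Delta Y_\tau}(\xi-\xi')\,|\mathsf p(\xi')|^{-1/2}.$$

For a small fixed $c>0$, there are $\gtrsim\tau^{2d}$ pairs with $|\xi|,|\xi'|\le c\tau$ and $|\xi-\xi'|\ge c\tau/2$. On these pairs, $|\mathsf p|\lesssim\tau^2$ and $|\widehat\rho((\xi-\xi')/\tau)|\ge\frac12$. Consequently,
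$$\mathbb E\|A\|_{\rm HS}^2\gtrsim\tau^{2d}\,\tau^{-4}\,\tau^{4-2s-d}=\tau^{d-2s},$$
which diverges for every $s<1$. On the other hand, (2.4), (3.3), and the proof of Lemma 5.1 give
$$\|A\|_{\ell^2\to\ell^2}\prec\tau^{\frac12-s}.$$
As in [Seo, Appendix A], the iteration closes in the operator norm, while the Hilbert–Schmidt norm is too large.

## References

[AN] K. Abraham, R. Nickl, *On statistical Calderón problems*, Math. Stat. Learn. 2 (2019).

[AP] K. Astala, L. Päivärinta, *Calderón's inverse conductivity problem in the plane*, Ann. of Math. 163 (2006).

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[Bog] V. Bogachev, *Gaussian Measures*, Amer. Math. Soc., 1998.

[Bou] J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).

[Br] R. Brown, *Global uniqueness in the impedance-imaging problem for less regular conductivities*, SIAM J. Math. Anal. 27 (1996).

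[Cal] A. P. Calderón, *On an inverse boundary value problem*, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro, 1980.

[CHL] P. Caro, T. Helin, M. Lassas, *Inverse scattering for a random potential*, Anal. Appl. 17 (2019).

[CMS] J.-C. Cuenin, K. Merz, E. Stefanescu, *Random Schrödinger operators on manifolds and abstract bounds for multiplier-type operators*, arXiv:2606.19075.

[CR] P. Caro, K. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016).

[DNY] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

[DS] M. Dunlop, A. Stuart, *The Bayesian formulation of EIT: analysis and algorithms*, Inverse Probl. Imaging 10 (2016).

[GO] A. Gloria, F. Otto, *An optimal variance estimate in stochastic homogenization of discrete elliptic equations*, Ann. Probab. 39 (2011).

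[Hab] B. Haberman, *Uniqueness in Calderón's problem for conductivities with unbounded gradient*, Comm. Math. Phys. 340 (2015).

[Häh] P. Hähner, *A periodic Faddeev-type solution operator*, J. Differential Equations 128 (1996).

[HKL] S. Ham, Y. Kwon, S. Lee, *Uniqueness in the Calderón problem and bilinear restriction estimates*, J. Funct. Anal. 281 (2021).

[HT] B. Haberman, D. Tataru, *Uniqueness in Calderón's problem with Lipschitz conductivities*, Duke Math. J. 162 (2013).

[Isa] V. Isakov, *On uniqueness of recovery of a discontinuous conductivity coefficient*, Comm. Pure Appl. Math. 41 (1988).

[Kec] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[KV] R. Kohn, M. Vogelius, *Determining conductivity by boundary measurements II. Interior results*, Comm. Pure Appl. Math. 38 (1985).

[LPS] M. Lassas, L. Päivärinta, E. Saksman, *Inverse scattering problem for a two dimensional random potential*, Comm. Math. Phys. 279 (2008).

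[Nac] A. Nachman, *Reconstructions from boundary measurements*, Ann. of Math. 128 (1988).

[Nov] R. Novikov, *Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$*, Funct. Anal. Appl. 22 (1988).

[PPU] L. Päivärinta, A. Panchenko, G. Uhlmann, *Complex geometrical optics solutions for Lipschitz conductivities*, Rev. Mat. Iberoam. 19 (2003).

[PV] F. Ponce-Vanegas, *A bilinear strategy for Calderón's problem*, Rev. Mat. Iberoam. 37 (2021).

[Seo] K. Seong, *Invariant Gibbs dynamics for the two-dimensional Zakharov-Yukawa system*, arXiv preprint, 2021.

[SU] J. Sylvester, G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987).

[Zin] Y. Zine, *Hyperbolic sine-Gordon model beyond the first threshold*, arXiv:2504.07944.
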